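\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\bl}{{\boldsymbol{\lambda}}}
\newcommand{\bmu}{{\boldsymbol{\mu}}}
\newcommand{\bnu}{{\boldsymbol{\nu}}}
\newcommand{\bd}{{\mathbf d}}
\newcommand{\be}{{\mathbf e}}
\newcommand{\bw}{{\mathbf w}}
\newcommand{\CH}{\mathcal H}
\newcommand{\CM}{\mathcal M}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CR}{\mathcal R}
\newcommand{\CV}{\mathcal V}
\newcommand{\CG}{\mathcal G}
\newcommand{\CL}{\mathcal L}
\newcommand{\kk}{\Bbbk}
\newcommand{\TT}{\mathbb T}
\newcommand{\sT}{\mathsf T}
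\newcommand{\sR}{\mathsf R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\up}{^{\uparrow}}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\Des}{Des}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\im}{im}

\title{Macdonald positivity in higher rank\\ and the canonical basis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The torus fixed points of the Hilbert scheme of the plane correspond to the modified Macdonald functions, which are Schur positive by a theorem of Haiman. We extend this theorem to the affine Laumon spaces, the moduli spaces of $U(r)$ instantons with a full surface defect. We identify their equivariant K-theory with the Hall algebra of the cyclic quiver, so that each fixed point becomes the law of an explicit random nilpotent module over a finite field. This gives a Haglund--Haiman--Loehr formula in every rank. We then prove that the fixed point classes expand in Lusztig's dual canonical basis with coefficients that are polynomials with non-negative integer coefficients. These polynomials are the fixed point restrictions of a basis of the integral K-theory. Forgetting the defect realizes the generalized Macdonald functions of level $r$ as laws of random nilpotent matrices with a flag.
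\end{abstract}

\tableofcontents

\section{Introduction}

The generalized Macdonald functions of level $r$ were defined in \cite{AFHKSY} for the needs of the five-dimensional AGT correspondence. They are labeled by $r$-tuples of partitions and depend on $r$ weights. Geometrically, they represent the torus fixed points in the K-theory of the moduli space $\CM(r,n)$ of $U(r)$ instantons. Much of the algebraic theory of Macdonald functions has been carried over to them. Factorized matrix elements were found in \cite{FOS}, and a Lax operator in \cite{Mickler}. Bourgine, Cassia and Stoyan \cite{BCS} obtained Pieri rules, a reproducing kernel, a five-term relation and, subject to a conjecture, the Garsia--Haiman--Tesler identity.

Two central theorems of the case $r=1$ are of a different kind. Haiman \cite{Haiman} proved that the modified Macdonald functions are Schur positive. Haglund, Haiman and Loehr (HHL) \cite{HHL} wrote their monomial coefficients as sums over fillings. To our knowledge, neither theorem has had a counterpart for instantons of rank $r>1$. In the bosonic basis the obstacle appears in degree one, where \cite{BCS} gives
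\[
P_{\varnothing,[1]}(\mathbf x,\mathbf y|Q)=p_1(\mathbf y)+\frac{1-t/q}{1-Q}\,p_1(\mathbf x).
\]
The coefficients have poles and no definite sign. Part of the problem is therefore to find what should replace the Schur functions.

We solve this problem for instantons with a full surface defect. The surface defect is one of the directions singled out at the end of \cite{BCS}. The moduli spaces are the affine Laumon spaces $\CM_\bd$, with $\bd\in\mathbb N^r$. They are the components of the locus in $\CM(r,n)$ fixed by a cyclic group of order $r$, and their torus fixed points are the same $r$-tuples of partitions. For $r=1$ they are the Hilbert schemes. Their K-theory is the universal Verma module of $U_v(\widehat{\mathfrak{gl}}_r)$ \cite{BF,Tsymbaliuk,Negut}, and the fixed points form its affine Gelfand--Tsetlin basis. The Schur functions will be replaced by the dual canonical basis.

\paragraph{Main results.}
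An $r$-tuple of partitions $\bl$ also labels a nilpotent representation of the cyclic quiver with $r$ vertices. To $\bl$ we attach a random triangular representation over $\mathbb F_q$. Most of its allowed entries are uniform. The others, attached to certain cells $c$ of $\bl$, vanish with ``probability'' $z_c$, a monomial in $q^{\pm1}$ and in $r$ equivariant parameters $z_0,\dots,z_{r-1}$. The law of its isomorphism class is an element $H_\bl$ of the Hall algebra $\CH$.

The first result, Theorem~\ref{thm:iso}, is that these laws are the fixed point classes. There is a unique isomorphism
\[
\Theta:\ \bigoplus_\bd K_\TT(\CM_\bd)_{\rm loc}\longrightarrow\CH
\]
that preserves the vacuum and turns Hecke correspondences into multiplication, and it sends the skyscraper sheaf $\CO_\bl$ to $H_\bl$. An HHL formula in every rank follows (Theorem~\ref{thm:HHL}).

The second and principal result, Theorem~\ref{thm:pos}, is Macdonald positivity in every rank. If $b_\bmu$ is the basis of $\CH$ dual to Lusztig's canonical basis, then
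\begin{equation}\label{eq:main}
H_\bl=\sum_\bmu K_{\bmu\bl}\,b_\bmu,
\qquad K_{\bmu\bl}\in\mathbb N[q^{\pm1},z_0,\dots,z_{r-1}].
\end{equation}
For $r=1$ the $K_{\bmu\bl}$ are the Kostka--Macdonald coefficients, up to a power of $q$. At $z=0$ they are affine Kazhdan--Lusztig polynomials. For $d_0=0$ the spaces $\CM_\bd$ are the ordinary Laumon spaces, whose fixed points give the Gelfand--Tsetlin basis of a Verma module of type $A_{r-1}$ \cite{BF,FFFR}. In that case \eqref{eq:main} is a positivity theorem for the Gelfand--Tsetlin basis.

The third result, Theorem~\ref{thm:procesi}, is that the non-localized group $K_\TT(\CM_\bd)$ has a basis $\CP_\bmu$ with $\CP_\bmu|_\bl=K_{\bmu\bl}$. For $r=1$ these are the classes of the summands of the Procesi bundle. Finally, Proposition~\ref{prop:GMP} carries the random model over to the generalized Macdonald functions themselves.

We do not prove that the $\CP_\bmu$ are classes of vector bundles. For $\CM(r,n)$, that is without the defect, we obtain positivity only in a spanning family and not in a basis.

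\paragraph{Earlier work.}
Several ideas come from the case $r=1$. The random model was suggested by Mellit's description of Macdonald functions as counts of lattices with a nilpotent endomorphism \cite{Mellit}, and it is a matrix form of the weighted Dyck paths of \cite{CM}. Our proof of the Pieri rule uses colored versions of the cycling and column exchange rules of Kim, Lee and Oh \cite{KLO}, in the manner of the Knop--Sahi recursion \cite{KS}. The relation between LLT polynomials and ideals of triangular matrices is in \cite{PS,Gagnon}. Positivity was first deduced from the HHL expansion by Grojnowski and Haiman \cite{GH}. For recent proofs of the two rank one theorems, see \cite{ChoOh,Kostka}. The wreath Macdonald and Kostka--Shoji polynomials (see \cite{OS}) are also attached to cyclic quivers, but they are different objects and do not depend on $r$ weights.

\paragraph{Organization.}
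Section~\ref{sec:setup} recalls the Hall algebra and the affine Laumon spaces. Section~\ref{sec:laws} defines $H_\bl$ and proves the Pieri rule. Section~\ref{sec:pos} contains the HHL formula and the positivity theorem. Section~\ref{sec:GMP} returns to generalized Macdonald functions. Two geometric computations are placed in the appendix.

\paragraph{Multi-partitions.}
Fix $r\ge1$. A \emph{color} is an element of $\mathbb Z/r\mathbb Z$, and $\bl=(\lambda^{(\alpha)})$ is a tuple of partitions indexed by colors. The part $\lambda^{(\alpha)}_{n+1}$, with $n\geq0$, consists of boxes $(\alpha,n,i)$ with $0\le i<\lambda^{(\alpha)}_{n+1}$. Such a box has color $\alpha+i$ and weight $u_\alpha q^n\kappa^i$. We set
\[
z_a=\kappa\,u_a/u_{a+1},\qquad \CR=\mathbb Z[q^{\pm1},\kappa^{\pm1},u_0^{\pm1},\dots,u_{r-1}^{\pm1}],
\]
and work over the fraction field of $\CR$. For a virtual character $E=\sum_i m_iw_i$ we write $E^\vee=\sum_i m_iw_i^{-1}$ and $\Lambda[E]=\prod_i(1-w_i)^{m_i}$.

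\section{Hall algebra and affine Laumon spaces}\label{sec:setup}

\subsection{The Hall algebra of the cyclic quiver}

Let $\kk=\mathbb F_q$. A \emph{module} is a finite-dimensional $\kk$-vector space $V=\bigoplus_aV_a$, graded by colors, with a nilpotent endomorphism $x$ of degree $+1$. The indecomposable modules are the \emph{segments}, with basis $v,xv,\dots,x^{h-1}v$. The color of $v$ is the \emph{top color} of the segment. A module has \emph{type} $\bl$ if the lengths of its segments of top color $\alpha$ are the parts of $\lambda^{(\alpha)}$. We write $\bnu\le\bmu$ if the orbit of type $\bnu$ lies in the closure of the orbit of type $\bmu$, inside the space $\Rep_\bd$ of degree one endomorphisms of a graded space of dimension $\bd$.

Let $\CH$ be the vector space with basis the types $[\bl]$. We think of its elements as signed measures, and call them \emph{laws} when the total mass is $1$. Define $[M]\diamond[N]$ to be the law of the middle term of a uniformly random element of $\Ext^1(M,N)$. Up to a rescaling of the basis and a twist by the Euler form, this is Ringel's Hall algebra. Its structure constants are rational functions of $q$ \cite{Ringel}. We prove each identity over every finite field and then regard $q$ as an indeterminate.

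We only need right multiplication by the semisimple module $S_\be$ of dimension $\be$. The product $[V,x]\diamond[S_\be]$ is the law of $(V\oplus S_\be,\,x+\phi)$, where $\phi:V\to S_\be$ is a uniformly random map of degree $+1$.

Functions on types are paired with $\CH$ by $\langle[\bl],g\rangle=g(\bl)$. For a sequence $\bw=(\be^1,\dots,\be^h)$ of dimension vectors, let $\Phi_\bw(V,x)$ be the number of graded flags
\begin{equation}\label{eq:flag}
V=V^0\supset V^1\supset\dots\supset V^h=0,\qquad xV^{s-1}\subset V^s,\qquad\dim V^{s-1}/V^s=\be^s .
\end{equation}
The pairs formed by $x$ and such a flag make up a smooth variety, with a projective map $\pi_\bw$ to $\Rep_\bd$. Let $\bw(\bmu)$ be the sequence given by the flag $V^s=\ker x^{h-s}$ of a module of type $\bmu$, where $h$ is the largest part of $\bmu$.

\begin{lemma}\label{lem:flags}
The map $\pi_{\bw(\bmu)}$ is a resolution of the closure of the orbit of type $\bmu$, and it is an isomorphism over that orbit. The functions $\Phi_{\bw(\bmu)}$ are unitriangular for $\le$. The products $[S_{\be^1}]\diamond\dots\diamond[S_{\be^h}]$ with $(\be^1,\dots,\be^h)=\bw(\bmu)$ form a basis of $\CH$.
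\end{lemma}

\begin{proof}
Fix a flag with dimensions $\bw(\bmu)$. The $x$ satisfying \eqref{eq:flag} form a vector space. Those for which all the maps $V^{s-1}/V^s\to V^s/V^{s+1}$, $1\le s<h$, are injective form a dense open subset. For them the flag is the kernel flag, so they have type $\bmu$. Conversely, if $x$ has type $\bmu$, then $V^{s}\subset\ker x^{h-s}$ is an equality by dimension. This gives the first two claims. The product in the last claim is the law of a uniform element of the vector space above. It is therefore triangular with non-zero diagonal.
\end{proof}

Let $\IC_\bmu$ be the $\ell$-adic intersection complex of the orbit closure, normalized to be the constant sheaf in degree $0$ on the orbit. Let $C_\bmu(\bnu)$ be the trace of Frobenius on its stalk at a point of type $\bnu$. By a theorem of Lusztig \cite[\S11]{Lusztig90}, $C_\bmu(\bnu)$ is a polynomial in $q$ independent of the field, namely an affine Kazhdan--Lusztig polynomial. The matrix $(C_\bmu(\bnu))$ is unitriangular. Up to powers of $q^{1/2}$, the $C_\bmu$ form the canonical basis of the Hall algebra \cite{Lusztig90,VV}. The \emph{dual canonical basis} of $\CH$ is defined by $\langle b_\bmu,C_\bnu\rangle=\delta_{\bmu\bnu}$.

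\subsection{Affine Laumon spaces}

We use the chainsaw description of $\CM_\bd$; see \cite{FR} and \cite[\S3]{Negut}. Take complex vector spaces $V_a$ of dimension $d_a$, lines $W_a$, and maps
\[
X_a:V_a\to V_a,\quad Y_a:V_a\to V_{a+1},\quad I_a:W_a\to V_a,\quad J_a:V_a\to W_{a+1},
\]
subject to
\begin{equation}\label{eq:ADHM}
X_{a+1}Y_a-Y_aX_a+I_{a+1}J_a=0 .
\end{equation}
The data are stable if the image of $I$ generates $V$ under $X$ and $Y$. The space $\CM_\bd$ is the quotient of the stable locus by $\prod_aGL(V_a)$. It is smooth, and projective over the affine quotient.

The torus $\TT=(\mathbb C^\times)^{r+2}$ acts by scaling $X$, $Y$ and the $W_a$. Its fixed points are the $\bl$ with $d_a$ boxes of color $a$, and their skyscraper sheaves $\CO_\bl$ form a basis of the localized K-theory. We name the characters of $\TT$ so that $W_a^*$ has character $u_a$ and the fiber of $V_a^*$ at $\bl$ has character $\CV_a$, the sum of the weights of the boxes of color $a$. The cotangent space is then
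\begin{equation}\label{eq:cotangent}
T^*_\bl=\sum_a\Big(\CV_aE_a^\vee+\frac{u_{a+1}}{q\kappa}\CV_a^\vee\Big),
\qquad E_a=u_a-(1-q)(\CV_a-\kappa\CV_{a-1}).
\end{equation}
The difference $\CV_a-\kappa\CV_{a-1}$ telescopes along each part, which gives
\begin{equation}\label{eq:E}
E_a=\chi_0+(1-q)\sum_j\chi_j,\qquad \chi_0=u_aq^{\ell(\lambda^{(a)})}.
\end{equation}
Here $j$ runs over the parts whose last box has color $a-1$, and $\chi_j$ is the weight of the box that would lengthen that part.

\paragraph{Hecke correspondences.}
Let $Z$ be the variety of pairs formed by a point $(V',X,Y,I,J)$ of $\CM_{\bd+\be}$ and a graded $X$-stable subspace $N\subset V'$ of dimension $\be$ killed by $Y$ and $J$. It has a projective map $\mathrm{pr}_+$ to $\CM_{\bd+\be}$, and a map $\mathrm{pr}_-$ to $\CM_\bd$ given by $V'/N$. Put
\[
f_\be=\prod_a(q^{-1};q^{-1})_{e_a}\cdot\mathrm{pr}_{+*}\,\mathrm{pr}_-^* .
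\]
Correspondences of this kind are used in \cite{BF,Tsymbaliuk,Negut}. The fixed points of $Z$ are the pairs $\bl\subset\bmu$ such that $\bmu/\bl$ has $e_a$ boxes of color $a$ and at most one box in each part. Let $N_a$ be the sum of the weights of these $e_a$ boxes. Appendix~\ref{app:Z} checks that $Z$ is smooth and computes its cotangent spaces. Localization then gives
\begin{equation}\label{eq:hecke}
f_\be\,\CO_\bl=\sum_\bmu\psi_{\bmu/\bl}\,\CO_\bmu,\qquad
\psi_{\bmu/\bl}=\prod_a\frac{(q^{-1};q^{-1})_{e_a}}{\Lambda\big[N_aE_a^\vee-(1-q^{-1})N_aN_a^\vee\big]},
\end{equation}
where $E_a$ is evaluated at $\bl$.

\section{Macdonald laws}\label{sec:laws}

\subsection{Definition}

A \emph{diagram} $\gamma$ is a finite list of segments. We draw them from left to right as columns of cells standing on a common line. A column of height $h$ and top color $\alpha$ has cells of colors $\alpha,\alpha+1,\dots,\alpha+h-1$ from top to bottom. The \emph{reading order} $\prec$ goes through the rows from top to bottom, and through each row from left to right.

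For a cell $c$, let $\tau(c)$ be the top cell of its column. Let $n(c)$ be the number of top cells that have the color of $c$ and strictly precede $c$. If $c$ is not a top cell, let $c\up$ be the cell just above it, and set
\begin{equation}\label{eq:zc}
z_c=q^{\,n(\tau(c))-n(c)}\prod_{c'\text{ above }c}z_{\col(c')},
\end{equation}
where $c'$ runs over the column of $c$.

Let $V$ have a basis $v_c$ indexed by the cells and graded by color. Let $\fn_\gamma$ be the space of operators $x$ that kill the bottom cells and satisfy, for each non-top cell $c$,
\begin{equation}\label{eq:model}
x\,v_{c\up}=\xi_c\,v_c+\sum_{c'\succ c,\ \col(c')=\col(c)}\xi_{cc'}\,v_{c'} .
\end{equation}
We call the $\xi_c$ the \emph{corners} and the $\xi_{cc'}$ the \emph{free entries}.

\begin{definition}
Choose all these entries independently. Each free entry is uniform in $\kk$. The corner $\xi_c$ has mass $z_c$ at $0$, and mass $(1-z_c)/(q-1)$ at each non-zero value. Then $H_\gamma\in\CH$ is the law of the type of $(V,x)$. We put $H_\bl=H_\gamma$, where $\gamma$ lists the segments of $\bl$ by weakly increasing height.
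\end{definition}

The masses are polynomials in the $z_a$, so the probabilistic language is only a way to describe finite sums. We record three properties.

\begin{enumerate}
\item[(P1)] Let $B$ be the group of graded automorphisms that send each $v_c$ into the span of the $v_{c'}$ with $c'\succeq c$. The map $c\mapsto c\up$ preserves the order, and the bottom cells come last. Hence $B$ preserves $\fn_\gamma$ and multiplies each corner by a character. The measure is therefore $B$-invariant.
\item[(P2)] Cells in the same row have different colors if their columns have different bottom colors. So the model depends only on the relative order of the columns that share a bottom color.
\item[(P3)] Suppose the heights are weakly increasing. The rows define a flag as in \eqref{eq:flag}, with dimensions $\bw(\bl)$. In each color, $x$ maps a row to the non-top cells of the next row by a square triangular matrix whose diagonal entries are corners. By the proof of Lemma~\ref{lem:flags},
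\begin{equation}\label{eq:triang}
H_\bl=\prod_c(1-z_c)\,[\bl]+\text{lower terms},\qquad H_\bl\big|_{z=0}=[\bl].
\end{equation}
In particular the $H_\bl$ form a basis of $\CH$.
\end{enumerate}
The column of the part $\lambda^{(\alpha)}_{n+1}$ has $n(\tau)=n$, provided that identical columns are numbered from left to right.

\subsection{Exchange relation}

In each color, the bottom cells span a subspace of $\ker x$. The terminal segments of the bottom row define a complete flag in this subspace. Let $\widehat H_\gamma$ be the law of the isomorphism class of $(V,x)$ together with these flags.

Consider two adjacent columns with the same bottom color. Exactly one member of the flag separates their bottom cells. Let $\sT$ be the operator on laws that replaces this member by one of the $q$ other subspaces lying between its two neighbors, chosen uniformly.

\begin{proposition}\label{prop:exchange}
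Let the left column have height $h$ and top cell $\tau$, and let the right column have height $h'\ge h$ and top cell $\tau'$. Put
\[
\rho=q^{\,n(\tau')-n(\tau)}\prod_cz_{\col(c)},
\]
where $c$ runs over the $h'-h$ highest cells of the right column. If $h=h'$, then $\sT\widehat H_\gamma=\widehat H_\gamma$. If $h<h'$ and $\gamma'$ is obtained by exchanging the two columns, then
\begin{equation}\label{eq:exchange}
\widehat H_{\gamma'}=\big(p+(1-p)\sT\big)\widehat H_\gamma,\qquad p=\frac{(q-1)\rho}{q-\rho}.
\end{equation}
In particular, $H_\gamma$ does not depend on the order of the columns.
\end{proposition}

\begin{proof}
Put $\sR=s+s'\sT$, with $s=(q-1)\rho$ and $s'=q(1-\rho)$, so that $s+s'=q-\rho$. If $h=h'$, then $\rho=q$ and $\sR=q(q-1)(1-\sT)$. In both cases the claim is therefore $\sR\widehat H_\gamma=(q-\rho)\widehat H_{\gamma'}$.

\emph{Reduction to two columns.} For $i\le h$, let $U_i$ be the plane spanned by the two cells at height $i$. Let $\ell_i\subset U_i$ be the line of the right cell. The matrix $x$ has blocks $\phi_i:U_{i+1}\to U_i$ for $i<h$. If $h<h'$, it also has a block $\phi_h\in U_h$, coming from the cell at height $h+1$.

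The two cells spanning $U_i$ are consecutive in the reading order. Hence every other block with source or target $U_i$ is either zero or uniform. The joint law of the entries outside the $\phi_i$ is thus invariant under $\prod_iGL(U_i)$. It is also the same for $\gamma$ and $\gamma'$. Indeed, the exchange alters $n(c)$ for a single cell, the cell of the longer column at height $h$. So it is enough to compare the laws of $(\phi_\bullet,\ell_1)$ after averaging over $\prod_iGL(U_i)$.

For $i<h$, let $\zeta_i$ and $\zeta_i'$ be the parameters \eqref{eq:zc} of the left and right cells at height $i$ in $\gamma$. Then $\zeta_i'=\rho\zeta_i$, and these two parameters are exchanged in $\gamma'$. If $h<h'$, the cell of the longer column at height $h$ has parameter $\rho/q$ in $\gamma$ and $\rho$ in $\gamma'$.

After averaging, the lines $\ell_i$ are independent and uniform. Up to a constant, the mass of $(\phi_\bullet,\ell_\bullet)$ is a product of a factor $M_{\zeta_i,\zeta_i'}(\phi_i,\ell_{i+1},\ell_i)$ for each $i<h$ and a top factor depending on $(\phi_h,\ell_h)$. Each factor is invariant under the general linear groups. We sum over $\ell_2,\dots,\ell_h$. Since $\sR$ is a symmetric kernel on lines, it suffices to move it upward through one factor at a time.

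\emph{One row.} We claim that, for $\zeta'=\rho\zeta$, applying $\sR$ to the target line in $M_{\zeta,\zeta'}(\phi,\ell,\ell')$ gives the same result as applying $\sR$ to the source line in $M_{\zeta',\zeta}$. Both sides are invariant, so we compare the masses of orbits.

Rank $0$ has mass $\zeta\zeta'/q$ in both laws, and $\sR$ multiplies it by $s+s'$. Rank $2$ has mass $(1-\zeta)(1-\zeta')$ in both laws, concentrated on $\phi\ell=\ell'$. On both sides, $\sR$ splits it between $\phi\ell=\ell'$ and $\phi\ell\neq\ell'$ with factors $s$ and $s'$. In rank $1$ there are four orbits, and $M_{\zeta,\zeta'}$ gives them the masses
\[
\begin{array}{c|cc}
 &\ell'=\im\phi&\ell'\ne\im\phi\\\hline
\ell=\ker\phi& m_0=\zeta\zeta'(1-q^{-1})& m_2=(1-\zeta)\zeta'\\
\ell\ne\ker\phi& m_1=\zeta(1-\zeta')&0
\end{array}
\]
The table of $M_{\zeta',\zeta}$ is the transpose. The operator $\sT$ always moves a line away from a given line, and it moves any other line onto the given one with probability $1/q$. So applying $\sR$ to $\ell'$ in $M_{\zeta,\zeta'}$ gives
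\[
\begin{pmatrix}sm_0+s'm_2/q&\ sm_2+s'\big(m_0+(1-q^{-1})m_2\big)\\ sm_1& s'm_1\end{pmatrix},
\]
and applying $\sR$ to $\ell$ in $M_{\zeta',\zeta}$ gives the transposed matrix. The matrix is symmetric, because
\[
s(m_1-m_2)=(q-1)(1-\rho)\zeta'=s'\big(m_0+(1-q^{-1})m_2\big).
\]
This proves the claim.

\emph{The top.} If $h=h'$, the top factor is constant, and $\sR$ multiplies it by $q-\rho=0$. If $h<h'$, consider the three orbits $\phi_h=0$, $\phi_h\in\ell_h\setminus0$ and $\phi_h\notin\ell_h$. Their masses for $\gamma$ are $(\rho/q,\,1-\rho/q,\,0)$. The operator $\sR$ turns these into
\[
(q-\rho)\,\big(\rho/q,\ \rho(1-q^{-1}),\ 1-\rho\big).
\]
The last triple gives the masses for $\gamma'$, where $\phi_h$ consists of a corner with parameter $\rho$ and a free entry.

The final assertion follows from \eqref{eq:exchange} and (P2) by forgetting the flags.
\end{proof}

\subsection{Pieri rules}

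We build $S_\be$ one vector at a time. The new vectors must not map to one another, so we keep track of their span. A \emph{marked diagram} is a diagram in which some of the rightmost columns are marked. Let $N$ be the span of the bottom cells of the marked columns. In this subsection, $H_\gamma$ denotes the law of the triple $(V,x,N)$.

For a color $a$, let $\mathsf A_a$ be the following operator on such laws. Adjoin a vector $v_*$ of color $a$ with $xv_*=0$. Replace $x$ by $x+\phi(\cdot)v_*$ on $V$, where $\phi$ is a uniform linear form on $V_{a-1}/N_{a-1}$. Replace $N$ by $N\oplus\kk v_*$. If we start from $N=0$, apply each $\mathsf A_a$ exactly $e_a$ times and then forget $N$, we obtain right multiplication by $[S_\be]$.

Let $\gamma$ be a marked diagram whose unmarked columns have weakly increasing heights. Number the unmarked columns of bottom color $a-1$ from $1$ to $m$, and let $\tau_j$ be their top cells. Let $L$ be the number of all columns of top color $a$. Put
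\[
y_j=q^{\,n(\tau_j)-L}\prod_{c\text{ in column }j}z_{\col(c)} .
\]
The $y_j$ are distinct. Call $j$ \emph{leading} if $j=1$ or column $j$ is taller than column $j-1$. Otherwise these two columns are identical, and $y_j=qy_{j-1}$.

Let $\gamma_0$ be obtained from $\gamma$ by appending a marked column with a single cell of color $a$. Let $\gamma_j$ be obtained by adding a cell of color $a$ at the bottom of column $j$, moving this column to the far right, and marking it.

\begin{lemma}\label{lem:step}
We have $\mathsf A_aH_\gamma=\theta_0H_{\gamma_0}+\sum_{j\text{ leading}}\theta_jH_{\gamma_j}$, where
\begin{equation}\label{eq:theta}
\theta_0=\prod_{l=1}^m\frac{q^{-1}-y_l}{1-y_l},\qquad
\theta_j=\frac{1-q^{-1}}{1-y_j}\prod_{l\ne j}\frac{q^{-1}y_j-y_l}{y_j-y_l}.
\end{equation}
\end{lemma}

\begin{proof}
By (P2) we may assume that columns $1,\dots,m$ stand at the far left. Let $F_1\supset\dots\supset F_{m+1}=N_{a-1}$ be the members of the flag of color $a-1$ given by their bottom cells. Let $\sT_l$ be the operator that resamples $F_{l+1}$.

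Given a law $\fm$ of modules with flags and $1\le k\le m$, let $Q_k(\fm)$ be the law of the extension in which $\phi$ is uniform among the forms that vanish on $F_{k+1}$ but not on $F_k$. Let $Q_0(\fm)$ be the law in which $\phi$ is uniform among the forms that vanish on $F_1$. Directly from the definitions,
\begin{equation}\label{eq:QT}
Q_k(\sT_k\fm)=Q_{k+1}(\fm),\qquad Q_k(\sT_l\fm)=Q_k(\fm)\quad\text{for }l>k\ge0 .
\end{equation}
Write $Q_k=Q_k(\widehat H_\gamma)$. Then
\begin{equation}\label{eq:uniform}
\mathsf A_aH_\gamma=\sum_{k=0}^m\omega_kQ_k,\qquad \sum_{k=0}^m\omega_k=1,\qquad \omega_k+\dots+\omega_m=1-q^{k-m-1}\quad(k\ge1).
\end{equation}
The definition of the model also gives $H_{\gamma_0}=Q_0$.

Let $j$ be leading, and let $\gamma^{(j)}$ be $\gamma$ with column $j$ moved to the far left. To pass from $\gamma^{(j)}$ to $\gamma_j$, one moves this column to the far right and raises it by one row. This preserves the reading order, the top cells and the parameters of the old cells. The new cell is read last and has parameter $y_j$. Comparing with \eqref{eq:model}, we find
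\[
H_{\gamma_j}=y_j\,Q_0(\widehat H_{\gamma^{(j)}})+(1-y_j)\,Q_1(\widehat H_{\gamma^{(j)}}).
\]
Columns $1,\dots,j-1$ are shorter than column $j$. Proposition~\ref{prop:exchange}, applied with $\rho=y_j/y_l$, gives
\[
\widehat H_{\gamma^{(j)}}=\big(p_1+(1-p_1)\sT_1\big)\cdots\big(p_{j-1}+(1-p_{j-1})\sT_{j-1}\big)\widehat H_\gamma,\qquad
1-p_l=\frac{y_j-y_l}{q^{-1}y_j-y_l}.
\]
By \eqref{eq:QT}, $H_{\gamma_j}$ is a combination of $Q_0,\dots,Q_j$ whose coefficients add up to $1$. For $1\le k\le j$, the coefficients of $Q_k,\dots,Q_j$ add up to $(1-y_j)\prod_{l<k}(1-p_l)$.

If $k$ is not leading, then $Q_k=Q_{k-1}$, by \eqref{eq:QT} and the case $h=h'$ of Proposition~\ref{prop:exchange}. So it suffices to compare with \eqref{eq:uniform} the total mass, and the sum of the coefficients of $Q_k,\dots,Q_m$ for each leading $k$. Put
\[
g_k(w)=\prod_{l\ge k}\frac{q^{-1}w-y_l}{w-y_l},
\]
and note that \eqref{eq:theta} vanishes when $j$ is not leading. The residue theorem for $g_1(w)/(w(w-1))$ gives $\theta_0+\sum_j\theta_j=1$. For leading $k$, the required sum is
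\[
(1-q^{-1})\sum_{j\ge k}\ \prod_{l\ge k,\ l\ne j}\frac{q^{-1}y_j-y_l}{y_j-y_l}.
\]
The non-leading $j$ may be included here, since they contribute zero. By the residue theorem for $g_k(w)/w$, this sum is $g_k(0)-g_k(\infty)=1-q^{k-m-1}$.
\end{proof}

\begin{proposition}\label{prop:pieri}
With the coefficients $\psi_{\bmu/\bl}$ of \eqref{eq:hecke}, we have $H_\bl\diamond[S_\be]=\sum_\bmu\psi_{\bmu/\bl}H_\bmu$.
\end{proposition}

\begin{proof}
Start from the diagram of $\bl$ with no marks, and apply Lemma~\ref{lem:step} repeatedly, one color after another. The unmarked columns stay in increasing order, and every column keeps its number $n(\tau)$. Each step lengthens an unmarked column or creates a new one. So the final diagram has a type $\bmu$ of the kind occurring in \eqref{eq:hecke}. Once the marks are forgotten, its law is $H_\bmu$ by Proposition~\ref{prop:exchange}.

The steps in one color do not affect the coefficients in another. Fix a color $a$ and let $e=e_a$. In the notation of \eqref{eq:E} we have $y_j=\chi_j/\chi_0$. Both formulas in \eqref{eq:theta} then read
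\[
\theta=\frac{1-q^{-1}}{\Lambda[wE^\vee-(1-q^{-1})]},
\]
where $w$ is the weight of the added box and $E=\chi_0+(1-q)\sum_j\chi_j$ is formed from the current diagram, with $j$ running over unmarked columns. Initially $E=E_a$, and the step replaces $E$ by $E-(1-q)w$. If the boxes are added in the order $w_1,\dots,w_e$, the product of the coefficients is therefore
\[
\frac{(1-q^{-1})^e}{\Lambda\big[N_aE_a^\vee-(1-q^{-1})N_aN_a^\vee\big]}\ \prod_{s<s'}\frac{1-q^{-1}w_s/w_{s'}}{1-w_s/w_{s'}} .
\]
An order occurs exactly when there is no pair $s<s'$ with $w_s=qw_{s'}$. For the other orders the last product vanishes, so we may sum over all $e!$ orders. By \cite[III, (1.4)]{Macdonald}, the sum of the last product is $(q^{-1};q^{-1})_e/(1-q^{-1})^e$. This gives \eqref{eq:hecke}.
\end{proof}

\subsection{Isomorphism between K-theory and the Hall algebra}

\begin{theorem}\label{thm:iso}
There is a unique linear map $\Theta:\bigoplus_\bd K_\TT(\CM_\bd)_{\rm loc}\to\CH$ such that $\Theta(\CO_\varnothing)=[0]$ and $\Theta(f_\be\,v)=\Theta(v)\diamond[S_\be]$ for all $\be$ and $v$. It is an isomorphism, and $\Theta(\CO_\bl)=H_\bl$ for every $\bl$.
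\end{theorem}

\begin{proof}
The map $\CO_\bl\mapsto H_\bl$ is an isomorphism by (P3). It intertwines the two actions by \eqref{eq:hecke} and Proposition~\ref{prop:pieri}. By Lemma~\ref{lem:flags}, the classes $f_{\be^h}\cdots f_{\be^1}\CO_\varnothing$ then span the K-theory, which gives uniqueness.
\end{proof}

\section{Positivity}\label{sec:pos}

\subsection{The HHL formula in higher rank}

Fix the diagram $\gamma$ of $\bl$ and a sequence $\bw=(\be^1,\dots,\be^h)$. A \emph{filling} of content $\bw$ is a map $\sigma$ from the cells to $\{1,\dots,h\}$ that takes the value $s$ on exactly $e^s_a$ cells of color $a$. Its descent set is
\[
\Des(\sigma)=\{c\text{ non-top}:\ \sigma(c\up)\ge\sigma(c)\}.
\]
Among the pairs $c\prec c'$ of cells of the same color, let $i_+(\sigma)$ count those with $\sigma(c)>\sigma(c')$. Let $i_-(\sigma)$ count those with $c$ non-top and $\sigma(c\up)\ge\sigma(c')$. Put $\inv(\sigma)=i_+(\sigma)-i_-(\sigma)$.

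\begin{theorem}\label{thm:HHL}
We have
\begin{equation}\label{eq:HHL}
\langle H_\bl,\Phi_\bw\rangle=\sum_{\sigma\text{ of content }\bw}q^{\inv(\sigma)}\prod_{c\in\Des(\sigma)}z_c .
\end{equation}
The formula remains true if the $z_c$ are replaced by independent variables.
\end{theorem}

\begin{proof}
Each $B$-orbit of graded flags contains exactly one coordinate flag $V^s=\langle v_c:\sigma(c)>s\rangle$. This orbit has $q^{i_+(\sigma)}$ points. By (P1), the event \eqref{eq:flag} has the same mass for all flags in the orbit. For the coordinate flag, the event says that the corners $\xi_c$ with $c\in\Des(\sigma)$ vanish, and that $i_-(\sigma)$ specified free entries vanish. Its mass is $q^{-i_-(\sigma)}\prod_{c\in\Des(\sigma)}z_c$.
\end{proof}

Setting $z=0$ shows that each $\Phi_\bw(\bl)$ is a Laurent polynomial in $q$, independent of the field. By Lemma~\ref{lem:flags}, the $\Phi_{\bw(\bmu)}$ and the $C_\bmu$ are then two bases of the $\mathbb Z[q^{\pm1}]$-module of functions on the types of dimension $\bd$. In particular, \eqref{eq:HHL} determines $H_\bl$, and the coefficients of $H_\bl$ lie in $\mathbb Z[q^{\pm1},z_0,\dots,z_{r-1}]$.

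\subsection{Expansion in the dual canonical basis}

The coefficients in \eqref{eq:main} are $K_{\bmu\bl}=\langle H_\bl,C_\bmu\rangle$. For a set $D$ of non-top cells, consider the affine subspace and the function
\[
A_D=\{x\in\fn_\gamma:\ \xi_c=1\text{ for }c\notin D\},\qquad \eta_D(x)=\sum_{c\in D}\xi_c .
\]
Fix a non-trivial additive character $\psi$ of $\kk$. Let $\CL_D$ be the pullback of the corresponding Artin--Schreier sheaf under $\eta_D$. Let $\delta$ be the number of free entries. Cohomology is taken over $\overline\kk$.

\begin{theorem}\label{thm:pos}
For all $r\geq1$ and all $\bl,\bmu$ of the same dimension vector,
\begin{equation}\label{eq:pos}
K_{\bmu\bl}=\sum_D\ \prod_{c\in D}z_c\ \sum_m q^{m-\delta}\dim H_c^{2m}\big(A_D,\IC_\bmu\otimes\CL_D\big).
\end{equation}
In particular, $K_{\bmu\bl}\in\mathbb N[q^{\pm1},z_0,\dots,z_{r-1}]$.
\end{theorem}

\begin{proof}
\emph{Exponential sums.} Let $\upsilon$ be the uniform law on $\kk^\times$, and let $\varepsilon$ be the point mass at $0$. The law of $\xi_c$ is $\upsilon+z_c(\varepsilon-\upsilon)$. Expanding the product over $c$ gives
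\[
H_\bl=\sum_D\Big(\prod_{c\in D}z_c\Big)\fm_D,
\]
where $\fm_D$ uses $\varepsilon-\upsilon$ for the corners in $D$ and $\upsilon$ for the others.

Let $g$ be a function of the type of $x$, and average it over the free entries. The diagonal torus of $B$ rescales the corners independently, so the average depends only on which corners vanish. If a function $\bar g$ on $\kk$ is constant on $\kk^\times$, then
\[
\int\bar g\,d\upsilon=\bar g(1),\qquad\int\bar g\,d(\varepsilon-\upsilon)=\bar g(0)-\bar g(1)=\sum_{\xi\in\kk}\psi(\xi)\bar g(\xi).
\]
Applying this to each corner, we obtain
\begin{equation}\label{eq:expsum}
\langle\fm_D,g\rangle=q^{-\delta}\sum_{x\in A_D(\kk)}\psi(\eta_D(x))\,g(x).
\end{equation}

\emph{Purity.} Let $\bw=\bw(\bmu)$ and $\mathcal Y=\pi_\bw^{-1}(A_D)$. Stratify $\mathcal Y$ by the $B$-orbit $\Omega_\sigma$ of the flag. The orbit $\Omega_\sigma$ is an affine space, on which a closed subgroup of the unipotent radical of $B$ acts simply transitively. By (P1), the unipotent radical fixes every corner, so it preserves $A_D$ and $\eta_D$. The stratum is therefore isomorphic to $\Omega_\sigma\times A_{D,\sigma}$, with $\eta_D$ depending on the second factor only. Here $A_{D,\sigma}\subset A_D$ is the set of $x$ compatible with the coordinate flag of $\sigma$.

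As in the proof of Theorem~\ref{thm:HHL}, $A_{D,\sigma}$ is defined by the vanishing of some free entries and of the corners in $\Des(\sigma)$. There are three cases.
\begin{itemize}
\item If $\Des(\sigma)\not\subset D$, it is empty.
\item If $\Des(\sigma)\subsetneq D$, it is an affine space on which $\eta_D$ is a non-constant affine function. The compactly supported cohomology of $\CL_D$ on the stratum then vanishes.
\item If $\Des(\sigma)=D$, it is an affine space on which $\eta_D=0$.
\end{itemize}
It follows that $H_c^*(\mathcal Y,\pi_\bw^*\CL_D)$ vanishes in odd degrees, and that all Frobenius eigenvalues in degree $2m$ equal $q^m$.

By Lemma~\ref{lem:flags}, $\pi_\bw$ is a projective resolution of the orbit closure. The decomposition theorem and the relative hard Lefschetz theorem \cite[\S\S5.3--5.4]{BBD} show that $\IC_\bmu$ is a direct summand of $R\pi_{\bw*}\overline{\mathbb Q}_\ell$, compatibly with Frobenius. By proper base change and the projection formula, $H_c^*(A_D,\IC_\bmu\otimes\CL_D)$ is a direct summand of $H_c^*(\mathcal Y,\pi_\bw^*\CL_D)$. So it is also even, with eigenvalues $q^m$ in degree $2m$.

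\emph{Conclusion.} The trace formula and \eqref{eq:expsum} give
\begin{equation}\label{eq:trace}
\langle\fm_D,C_\bmu\rangle=\sum_mq^{m-\delta}\dim H_c^{2m}(A_D,\IC_\bmu\otimes\CL_D).
\end{equation}
The same equality holds over every finite extension of $\kk$, with the same dimensions. On the other hand, Theorem~\ref{thm:HHL} with independent variables shows that each $\langle\fm_D,\Phi_{\bw'}\rangle$ is a Laurent polynomial in $q$, independent of the field. The same is then true of $\langle\fm_D,C_\bmu\rangle$. Hence \eqref{eq:trace} is an identity of Laurent polynomials, and \eqref{eq:pos} follows.
\end{proof}

\paragraph{Examples.}
For $r=1$, formula \eqref{eq:HHL} is a form of the HHL formula for $\widetilde H_\lambda[X;z_0,q]$, and $q^{n(\mu)}C_\mu(\nu)$ is the modified Kostka--Foulkes polynomial \cite{Lusztig81}. Here $n(\mu)=\sum_i(i-1)\mu_i$. Thus $K_{\mu\lambda}=q^{-n(\mu)}\widetilde K_{\mu\lambda}(z_0,q)$, and we recover Haiman's theorem. For instance, $H_{(2,1)}=(1-z_0q^{-2})[2,1]+z_0q^{-2}[1,1,1]$. Its pairings with $C_{(3)}$, $C_{(2,1)}$ and $C_{(1,1,1)}$ are $1$, $q^{-1}(q+z_0)$ and $q^{-3}\cdot qz_0$.

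For $r=2$ and $\bd=(1,1)$, order the types as $((2),\varnothing)$, $(\varnothing,(2))$, $((1),(1))$. With rows indexed by $\bl$,
\[
(K_{\bmu\bl})=\begin{pmatrix}1&z_0&z_0\\ z_1&1&z_1\\1&1&1\end{pmatrix}.
\]

For $r=4$, let $\bl$ consist of two segments of length $2$, with top colors $1$ and $2$. There are no free entries, and the corners have parameters $z_1/q$ and $z_2$. The orbit closure is a three-dimensional quadric cone, and $C_\bl$ equals $1+q$ at its vertex and $1$ elsewhere on it. Hence $K_{\bl\bl}=1+z_1z_2$.

\subsection{Procesi classes}

\begin{theorem}\label{thm:procesi}
The $\CR$-module $K_\TT(\CM_\bd)$ has a basis $\{\CP_\bmu\}$ such that $\CP_\bmu|_\bl=K_{\bmu\bl}$ for all $\bl$. Each sum \eqref{eq:HHL} is likewise the fixed point restriction of a class in $K_\TT(\CM_\bd)$.
\end{theorem}

\begin{proof}
For $\CG\in K_\TT(\CM_\bd)$, define a function on types by
\[
\hat\CG(\bnu)=\chi\big(\CM_\bd,\,\CG\otimes\Theta^{-1}[\bnu]\big),
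\]
with the Euler characteristic defined by localization. By Theorem~\ref{thm:iso},
\begin{equation}\label{eq:restr}
\CG|_\bl=\langle H_\bl,\hat\CG\rangle .
\end{equation}
It suffices to show that $\CG\mapsto\hat\CG$ is an isomorphism onto the $\CR$-valued functions.

\emph{Integrality.} By \eqref{eq:restr} and \eqref{eq:triang}, the denominator of $\hat\CG(\bnu)$ divides a product of factors $1-z_c$.

On the other hand, $\Theta^{-1}[\bnu]$ is a $\mathbb Q(q)$-linear combination of classes $f_{\be^h}\cdots f_{\be^1}\CO_\varnothing$, by Lemma~\ref{lem:flags}. These classes are supported on the closed set where $J=0$ and $Y$ is nilpotent. The functions on the affine quotient are generated by the traces of words in $X,Y$ and by such words placed between $J$ and $I$. On this closed set $X$ commutes with $Y$, so only the traces of powers of the $X_a$ survive. The set is therefore proper over an affine space on which $\TT$ acts through non-zero powers of $q$ of one sign. Hence $\hat\CG(\bnu)$ has a denominator in $\mathbb Z[q]$.

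The ring $\CR$ is factorial, and no $1-z_c$ has a non-unit factor in $\mathbb Z[q^{\pm1}]$. So $\hat\CG(\bnu)\in\CR$.

\emph{Determinants.} Choose a cocharacter for which the $u_a$ have degree $0$, $q$ has degree $1$, and $\kappa$ has very large degree. The generators of the functions on the affine quotient have negative degree. So the Bia{\l}ynicki-Birula cells, whose cotangent weights are those of negative degree, cover $\CM_\bd$. By Appendix~\ref{app:weights}, the conormal weights of the cell of $\bl$ are exactly the $z_c$.

The structure sheaves of the closures of the cells form an $\CR$-basis of $K_\TT(\CM_\bd)$ \cite[\S5.5]{CG}. Their matrix of restrictions is triangular, with diagonal entries $\prod_c(1-z_c)$. By \eqref{eq:triang}, its determinant equals that of the matrix of the $H_\bl$. Now \eqref{eq:restr} shows that $\CG\mapsto\hat\CG$ has determinant $\pm1$.

We define $\CP_\bmu$ by $\hat\CP_\bmu=C_\bmu$, and treat $\Phi_\bw$ in the same way.
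\end{proof}

\section{Generalized Macdonald functions}\label{sec:GMP}

We now forget the defect. Represent the colors by $\alpha=1,\dots,r$, with $r\equiv0$. A point of $\CM_\bd$ gives data on $V_0$:
\[
X_0,\qquad Y^r,\qquad \big(Y^{r-\alpha}I_\alpha\big)_\alpha,\qquad\big(J_{\alpha-1}Y^{\alpha-1}\big)_\alpha .
\]
Summing \eqref{eq:ADHM} around the cycle gives the ADHM equation for these data. They are stable, because \eqref{eq:ADHM} allows us to move every $X$ to the left of every $Y$. This defines an equivariant map $\varpi:\CM_\bd\to\CM(r,d_0)$, where the target has parameters $(q,\kappa^r)$ and weights $t_\alpha=u_\alpha\kappa^{r-\alpha}$. It sends $\bl$ to the multi-partition $\bl^\flat$ obtained by keeping only the boxes of color $0$. Up to normalization, the fixed point classes $\CO_\bnu$ of $\CM(r,n)$ are the generalized Macdonald functions \cite{BCS}.

For a module $V$, let $V^\flat$ be its quotient by the largest submodule with no component of color $0$. The maps $V_\alpha^\flat\to V_{\alpha+1}^\flat$ are injective for $1\le\alpha<r$. So $V^\flat$ is the same thing as the nilpotent operator $y=x^r$ on $V_0$ together with a flag
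\[
yV_0\subset V^\flat_1\subset\dots\subset V^\flat_{r-1}\subset V_0 .
\]
The isomorphism classes of these objects with $\dim V_0=n$ are labeled by $r$-tuples of partitions of total size $n$, and type $\bl$ reduces to type $\bl^\flat$. Let $\CH_n^\flat$ be their span.

\begin{proposition}\label{prop:GMP}
The law of $V^\flat$ under $H_\bl$ depends only on $\bnu=\bl^\flat$; call it $G_\bnu$. The map $\CO_\bnu\mapsto G_\bnu$ is an isomorphism $K_\TT(\CM(r,n))_{\rm loc}\to\CH_n^\flat$. Together with $\Theta$, it identifies $\varpi_*$ with $V\mapsto V^\flat$. For any $\bl$ with $\bl^\flat=\bnu$,
\begin{equation}\label{eq:GMPpos}
\CO_\bnu=\sum_\bmu K_{\bmu\bl}\ \varpi_*\Theta^{-1}(b_\bmu).
\end{equation}
\end{proposition}

\begin{proof}
Suppose that a column has bottom color $a\ne0$. By Proposition~\ref{prop:exchange} we may place it at the far right. Its bottom cell is then read last, and it spans a submodule of color $a$. Dividing by this submodule does not change $V^\flat$.

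The quotient has the law attached to the diagram in which this column is shortened and moved to the far left, or deleted if it had one cell. Indeed, the remaining cells keep their reading order and their parameters. Repeating this step, we reach the type whose segments all end in color $0$, and this type depends only on $\bl^\flat$.

By \eqref{eq:triang}, $G_\bnu$ reduces to $[\bnu]$ at $z=0$. So the $G_\bnu$ form a basis. The other claims follow from $\varpi_*\CO_\bl=\CO_{\bl^\flat}$ and \eqref{eq:main}.
\end{proof}

\paragraph{Example.}
For $n=1$, label the fixed points by $\alpha=1,\dots,r$. The corners have parameters $t_\alpha/t_\beta$ with $\beta>\alpha$, and
\[
G_\alpha=\sum_{\beta\ge\alpha}\frac{t_\alpha}{t_\beta}\prod_{\beta'>\beta}\Big(1-\frac{t_\alpha}{t_{\beta'}}\Big)\,[\beta].
\]
As for every $n$, the coefficients are Laurent polynomials in the weights, in contrast with the bosonic expansion quoted in the introduction.

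\section{Discussion}

We have extended Macdonald positivity and the HHL formula from Hilbert schemes to affine Laumon spaces of every rank. The identification of the fixed point classes needs only linear algebra over $\mathbb F_q$, and positivity needs in addition the decomposition theorem. Neither uses the geometry of the isospectral Hilbert scheme.

Three questions remain open. The first is whether the $\CP_\bmu$ are classes of vector bundles. This would be an $n!$ theorem for affine Laumon spaces, and the cohomology groups in \eqref{eq:pos} are candidates for the fibers. The second is whether $K_\TT(\CM(r,n))$ has an explicit basis with the same positivity. The classes $\varpi_*\Theta^{-1}(b_\bmu)$ in \eqref{eq:GMPpos} are in general linearly dependent. The third is to relate the laws $G_\bnu$ to the bosonic realization of \cite{BCS}, so that the five-term relation and the Garsia--Haiman--Tesler identity can be read in the random model.

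\appendix
\section{Geometric computations}

\subsection{The correspondence \texorpdfstring{$Z$}{Z}}\label{app:Z}

Fix $N\subset V'$, and let $\pi:V'\to V=V'/N$ be the projection. Let $\mathfrak p$ be the algebra of graded endomorphisms of $V'$ that preserve $N$. The variety $Z$ is the free quotient, by the units of $\mathfrak p$, of the set of stable solutions of \eqref{eq:ADHM} with
\[
X\in\mathfrak p,\quad Y_a\in\Hom(V_a,V'_{a+1}),\quad I_a\in\Hom(W_a,V_a'),\quad J_a\in\Hom(V_a,W_{a+1}).
\]
The equation takes values in $\bigoplus_a\Hom(V_a,V'_{a+1})$.

Suppose that $\epsilon=(\epsilon_a:V'_{a+1}\to V_a)$ annihilates the image of its differential. Varying $J$ gives $\epsilon I=0$. Varying $Y$ gives $\epsilon X=X\epsilon$. Varying $X$ by maps that kill $N$ gives $\epsilon Y\pi=\pi Y\epsilon$. So $\ker\epsilon$ contains the image of $I$ and is stable under $X$ and $Y$. Stability forces $\epsilon=0$. Hence $Z$ is smooth.

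Compared with $\CM_\bd$, the variable $X_a$ and the gauge group each gain $\Hom(V'_a,N_a)$. The variable $Y_{a-1}$ and the equation each gain $\Hom(V_{a-1},N_a)$. The variable $I_a$ gains $\Hom(W_a,N_a)$. At a fixed point $(\bl,\bmu)$, the characters therefore satisfy
\begin{align*}
T^*Z-T^*_\bl&=\sum_aN_a\Big(u_a^{-1}-(1-q^{-1})(\CV_a+N_a)^\vee+\kappa^{-1}(1-q^{-1})\CV_{a-1}^\vee\Big)\\
&=\sum_a\big(N_aE_a^\vee-(1-q^{-1})N_aN_a^\vee\big).
\end{align*}
The coefficient of $\CO_\bmu$ in $\mathrm{pr}_{+*}\mathrm{pr}_-^*\CO_\bl$ is $\Lambda[T^*_\bl]/\Lambda[T^*Z]$. This proves \eqref{eq:hecke}.

\subsection{Cotangent weights}\label{app:weights}

We show that the weights of $T^*_\bl$ of positive degree in $\kappa$ are the $z_c$, and that those of degree zero in $\kappa$ are negative powers of $q$. The computation is analogous to the one for $\CM(r,n)$ in \cite{NY}.

Identify the boxes of $\bl$ with the cells of its diagram, and let $w_c$ be the weight of $c$. The second term of \eqref{eq:cotangent} has negative degree in $\kappa$. By \eqref{eq:E}, a cell $c$ of color $a$ contributes to the first term
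\[
\frac{w_c}{u_aq^{\ell(\lambda^{(a)})}}+(1-q^{-1})\sum_j\frac{w_c}{\chi_j},
\]
where $j$ runs over the columns of bottom color $a-1$. Let column $j$ have height $h_j$, top color $\alpha_j$ and number $n_j=n(\tau_j)$. The term $w_c/\chi_j$ has non-negative degree exactly when there is a cell $c'$ lying $h_j$ steps above $c$. In that case $c'$ has color $\alpha_j$ and height greater than $h_j$, and $w_c/\chi_j=w_{c'}/(u_{\alpha_j}q^{n_j})$.

We regroup these terms according to $c'$. For a cell $c$ of color $a$, let $m(c)$ be the number of parts of $\lambda^{(a)}$ that are at least the height of $c$. The part of $T_\bl^*$ of non-negative degree in $\kappa$ is then
\[
\sum_c\frac{w_c}{u_a}\Big(q^{-\ell(\lambda^{(a)})}+(1-q^{-1})\sum_{n=m(c)}^{\ell(\lambda^{(a)})-1}q^{-n}\Big)=\sum_c\frac{w_c}{u_a\,q^{m(c)}},\qquad a=\col(c).
\]
If $c$ is not a top cell, then $m(c)=n(c)$, because the heights of the columns are weakly increasing. The term is then $z_c$. If $c$ is a top cell, the term is $q^{n(c)-m(c)}$, and $n(c)<m(c)$.

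\end{document}
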